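\documentclass[11pt, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\En}{\mathcal E}
\newcommand{\Ds}{D_{\mathrm s}}
\newcommand{\Du}{D_{\mathrm u}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\title[Entropy beyond one half]{Entropy beyond one half for eigenfunctions on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the scaling limits of the projectors onto single Laplace eigenfunctions of a compact hyperbolic surface. These limits are encoded by semiclassical measures. We prove that every such measure has entropy at least $\frac12+c_*$, for an absolute constant $c_*>0$. This improves the bound $\frac12$ of Anantharaman and Nonnenmacher, whose analogue for quantum cat maps is sharp. We also show that at least half of every weak limit of the densities $|\varphi_j|^2$ is absolutely continuous.
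\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a compact, connected, oriented surface of constant curvature $-1$, and let $\Delta_g$ be its non-negative Laplacian. Fix any orthonormal basis $\{\varphi_j\}$ of $L^2(M)$ with
\[\Delta_g\varphi_j=\lambda_j^2\varphi_j,\qquad 0=\lambda_0<\lambda_1\le\lambda_2\le\cdots.\]
Our subject is the high frequency behavior of the individual terms of the kernel
\[E_{(\lambda,\lambda+1]}(x,y)=\sum_{\lambda_j\in(\lambda,\lambda+1]}\varphi_j(x)\overline{\varphi_j(y)}.\]
The full sum is well understood. Only countably many geodesic loops are based at a given point, so the theorem of Canzani and Hanin \cite{CH} applies at every $x\in M$. It gives
\[\lambda^{-1}E_{(\lambda,\lambda+1]}\big(\exp_x(u/\lambda),\exp_x(v/\lambda)\big)\longrightarrow \tfrac1{2\pi}J_0(|u-v|),\]
together with all derivatives. Thus a random linear combination of the $\varphi_j$ in a unit window looks locally like the random plane wave. Berry \cite{Be} proposed that wave as a model for a \emph{single} eigenfunction. At the level of the two-point function, his proposal is a statement about the following objects.

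\begin{definition}
A measure $\mu$ on $S^*M$ is a \emph{semiclassical measure} if, along some subsequence,
$\langle A\varphi_j,\varphi_j\rangle\to\int\sigma_A\,d\mu$ for every classical pseudodifferential operator $A$ of order zero with principal symbol $\sigma_A$.
\end{definition}

Such a $\mu$ is a probability measure invariant under the geodesic flow. It describes the scaling limit of one term of the sum: for smooth vector fields $u,v$ and $\chi\in C(M)$,
\[\int_M\chi\,\varphi_j\big(\exp_x(u/\lambda_j)\big)\overline{\varphi_j\big(\exp_x(v/\lambda_j)\big)}\,dv_g\longrightarrow\int_{S^*M}\chi\,e^{i\langle u-v,\xi\rangle}\,d\mu .\]
The limit is the Bessel kernel exactly when $\mu$ is the Liouville measure. The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} asserts that this is always the case. The Kolmogorov--Sinai entropy $h(\mu)$ lies in $[0,1]$ and equals $1$ only for the Liouville measure, so the conjecture says that $h(\mu)=1$. Anantharaman and Nonnenmacher \cite{AN} proved that $h(\mu)\ge\frac12$. Our main result goes past this value.

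\begin{theorem}\label{T:entropy}
There is an absolute constant $c_*>0$ such that every semiclassical measure $\mu$ on every compact hyperbolic surface satisfies
\[h(\mu)\ge\tfrac12+c_*.\]
\end{theorem}

\begin{remark}
In particular, closed geodesics carry at most $\frac12-c_*$ of the mass of $\mu$. For quantum cat maps, Faure, Nonnenmacher and De Bi\`evre \cite{FND} constructed eigenstates with half of their mass on a periodic orbit and exactly half of the maximal entropy. A proof of Theorem \ref{T:entropy} must therefore use a feature that cat maps lack. Ours is that the holonomy between unstable horocycles is projective and not affine.
\end{remark}

\begin{remark}
The constant $c_*$ comes from Bourgain's projection theorem and is very small. We do not prove quantum unique ergodicity, and we do not treat variable curvature.
\end{remark}

The value $\frac12$ is also the threshold above which entropy forces a measure to spread over a set of positive area in $M$. We show that at least half of the mass lies strictly above it. Write $\mu=\int\mu_z\,d\mu(z)$ for the ergodic decomposition.

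\begin{theorem}\label{T:half}
Every semiclassical measure $\mu$ on $M$ satisfies
\[\mu\big\{z:\ h(\mu_z)>\tfrac12+c_*\big\}\ge\tfrac12 .\]
\end{theorem}

\begin{corollary}\label{C:ac}
If $|\varphi_j|^2dv_g$ converges weakly along a subsequence, then the absolutely continuous part of the limit has mass at least $\frac12$.
\end{corollary}

Positivity of the entropy is due to Anantharaman \cite{An}, and Rivi\`ere \cite{Ri} extended the bound of \cite{AN} to surfaces of variable negative curvature. Dyatlov and Jin \cite{DJ} proved that $\mu$ has full support, which implies neither a larger entropy nor an absolutely continuous part. For Hecke eigenfunctions on arithmetic surfaces the conjecture is a theorem of Lindenstrauss \cite{L2}. To our knowledge, neither $h(\mu)>\frac12$ nor the existence of an absolutely continuous part was known on a general hyperbolic surface. See \cite{No} for a recent survey.

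Our proof borrows several ideas. Playing two time windows against each other at the Ehrenfest time is the idea of \cite{AN}. Comparing the weights of low and high entropy was done for cat maps by Brooks \cite{Br}. Additive energy was brought into uncertainty principles by Dyatlov and Zahl \cite{DZ}; see also Cladek and Tao \cite{CT}. Bourgain and Dyatlov \cite{BD} combined sum-product estimates with the nonlinearity of M\"obius maps. The last three papers concern regular fractals, whereas the sets that arise here have no regularity. The new steps are an energy bound that needs only non-concentration, a use of its exceptional horocycles to gain on the other side of the uncertainty principle, and a proof that the bound applies to a definite part of the mass.

\section{Proof of Theorem \ref{T:entropy}}
Identify $S^*M$ with $X=\Gamma\backslash\mathrm{PSL}_2(\R)$. We give $X$ the Haar measure $dx$ that projects to $dv_g$, and the distance induced by a left-invariant metric. Put
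\[a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad n_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad \bar n_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.\]
The geodesic flow is $x\mapsto xa_t$, and $F\circ a_t$ denotes $x\mapsto F(xa_t)$. The stable and unstable horocycles through $x$ are $xn_s$ and $x\bar n_s$, and $\Ds,\Du$ are the derivatives along them. We have
\begin{equation}\label{E:rel}
n_sa_t=a_tn_{se^{-t}},\qquad \bar n_sa_t=a_t\bar n_{se^t},\qquad
n_t\bar n_s=\bar n_{s/(1+ts)}\begin{pmatrix}1+ts&t\\0&(1+ts)^{-1}\end{pmatrix}.
\end{equation}

Fix a sequence of eigenfunctions with semiclassical measure $\mu$. We write $\varphi$ for a member of it and $\frac14+\lambda^2$ for its eigenvalue. Limits and $o(1)$ refer to $\lambda\to\infty$ along the sequence. The right translates of $\varphi$ span a principal series representation, which we realize on $L^2(\R)$ by
\[\pi\begin{pmatrix}a&b\\c&d\end{pmatrix}f(y)=|a-cy|^{-1+2i\lambda}f\Big(\frac{dy-b}{a-cy}\Big).\]
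So there is a linear isometry $f\mapsto\Phi_f$ of $L^2(\R)$ into $L^2(X)$ that intertwines $\pi$ with right translation and maps the rotation invariant unit vector to $\varphi$. Fix a real $\gamma\in C_c^\infty(-1,1)$ with $\|\gamma\|_2=1$. For $w>0$ set $\gamma_w(y)=w^{-1/2}\gamma(y/w)$, and define probability measures on $X$ by
\[\nu_w=|\Phi_{\gamma_w}|^2\,dx,\qquad \nu=\nu_{\lambda^{-1/2}}.\]

\begin{lemma}\label{L:lift}
\textup{(i)} $\nu_w(F\circ a_t)=\nu_{we^{-t}}(F)$.

\textup{(ii)} If $F$ is real and Lipschitz with $|F|\le1$, and $\lambda^{-1}\le w_1\le w_2\le1$, then
\[|\nu_{w_1}(F)-\nu_{w_2}(F)|\le C\Big(w_2\|\Ds F\|_\infty+\frac{\|\Du F\|_\infty}{\lambda w_1}+\frac{\log\lambda}{\lambda}\Big).\]

\textup{(iii)} $\nu$ converges weakly to $\mu$.
\end{lemma}

For a bounded Borel set $A\subset\R$, let $|A|$ be its measure and let $|A|_r$ be the least number of intervals of length $r$ that cover it. Its \emph{additive energy} is
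\[\En(A)=\|\one_A*\one_A\|_2^2=\big|\{(s_1,s_2,s_3)\in A^3:\ s_1+s_2-s_3\in A\}\big|.\]
The energy is monotone, translation invariant, homogeneous of degree $3$, and at most $|A|^3$. Moreover $\En^{1/4}$ is subadditive, being a multiple of $\|\widehat{\one_A}\|_4$.

We deduce Theorem \ref{T:entropy} from two propositions. The first is an uncertainty principle between stable and unstable horocycles.

\begin{proposition}\label{P:unc}
Let $L=L(\lambda)\to\infty$ with $L\le\frac18\log\lambda$. Put $\delta=e^{-L}$, $W=L/(\delta\lambda)$ and $T_0=-\log W$. Let $F,F',H:X\to[0,1]$ be Lipschitz functions, depending on $\lambda$, with $W\|\Ds H\|_\infty+\|\Du H\|_\infty\to0$. Set
\[e_*=\sup_x\En\big(\{|s|\le1:F(x\bar n_s)\ne0\}\big)^{1/3},\qquad m_*=\sup_x\big|\{|s|\le1:F'(xn_s)\neq0\}\big|.\]
If $Le_*m_*/\delta\to0$, then
\begin{equation}\label{E:uncH}
\nu_W(HF)+\nu_{1/\lambda}\big(H\cdot(F'\circ a_{-T_0})\big)\le\nu_{1/\lambda}(H)+o(1).
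\end{equation}
If in addition $F$ and $F'$ are $\delta^{-1}$-Lipschitz, then
\begin{equation}\label{E:unc}
\nu(F)+\nu(F')\le1+o(1).
\end{equation}
\end{proposition}

The second says that a set has small energy in most projective coordinates. Put
\[\kappa=\tfrac1{100},\qquad \psi_t(s)=\frac{s}{1-ts}.\]
A \emph{profile} is a non-decreasing $1$-Lipschitz function $G$ on $[0,1]$ with $G(0)=0$. Given $\delta>0$, a Borel set $A\subset[-\frac12,\frac12]$ is \emph{$(G,\eta)$-bounded} if
\[|A\cap I|_{\delta^v}\le\delta^{G(u)-G(v)-\eta}\qquad\text{for all }0\le u\le v\le1\text{ and all intervals }I\text{ of length }\delta^u.\]

\begin{proposition}\label{P:energy}
There is an absolute constant $c_0\in(0,\kappa)$ such that the following holds for small $\delta$. Let $G,G'$ be profiles with
\begin{equation}\label{E:prof}
\min\{G(u),G'(u)\}\ge\kappa u-c_0\quad(0\le u\le1),\qquad G(1)\le1-\kappa.
\end{equation}
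If $A$ is $(G,c_0)$-bounded and $A'$ is $(G',c_0)$-bounded, then
\[\Big|\big\{t\in A':\ \En(\psi_t(A))\ge\delta^{3(1-G(1))+c_0}\big\}\Big|_\delta\le\delta^{-G'(1)+c_0}.\]
\end{proposition}

We prove Theorem \ref{T:entropy} in Section \ref{S:ded}, with
\[c=c_0/5,\qquad c_*=c/3000.\]
Lemma \ref{L:lift} and the two propositions are proved in Sections \ref{S:lift}--\ref{S:energy}.

\subsection{Deduction of Theorem \ref{T:entropy}}\label{S:ded}
The geodesic flow is expansive, so its entropy is upper semicontinuous. The dual form of the variational principle \cite[Theorem 9.12]{Wa} then gives
\begin{equation}\label{E:dual}
h(\mu)=\inf\{\mu(V):\ V\in C^\infty(X),\ P(-V)<0\},
\end{equation}
where $P$ is the topological pressure. Fix such a $V$. We must show that $\mu(V)\ge\frac12+c_*$.

Since the pressure is negative, for each $r>0$ the sums $\sum\exp(-\int_0^TV(ya_t)\,dt)$ over $(T,r)$-separated sets of points $y$ are bounded uniformly in $T$. Points of a short unstable arc whose parameters differ by at least $e^{-T}$ are $(T,r)$-separated for a fixed $r$. Hence, for all $x$, $T\ge0$ and $\tau$,
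\begin{equation}\label{E:count}
\Big|\Big\{|s|\le\tfrac12:\int_0^TV(x\bar n_sa_t)\,dt\le\tau\Big\}\Big|_{e^{-T}}\le Ce^\tau,\qquad \int_0^TV(xa_t)\,dt\ge-C.
\end{equation}
The same holds for stable arcs in backward time.

\subsubsection{Types}
Fix a large even integer $K$ and put $\eta=5/K\le c_0$. In this subsection constants $C$ may depend on $M$, $V$ and $K$. Let $L$ and $\delta$ be as in Proposition \ref{P:unc}. For $k\in\mathbb Z$, let $\w_k(x)$ be the point of $[0,1]$ nearest to
\[\frac KL\int_{kL/K}^{(k+1)L/K}V(xa_t)\,dt.\]
By \eqref{E:rel},
\begin{equation}\label{E:der}
|\Ds\w_k|\le CL^{-1}e^{-kL/K},\qquad|\Du\w_k|\le CL^{-1}e^{(k+1)L/K},
\end{equation}
and the derivative of $\w_k$ along the flow is $O(L^{-1})$. So $\w_k(x)$ changes by $o(1)$ in each of the following cases:
\begin{itemize}
\item $-K\le k<K$, and $x$ is moved by $O(\delta)$;
\item $k\ge0$, and $x$ is multiplied by a bounded upper triangular matrix;
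\item $k<0$, and $x$ is multiplied by a bounded lower triangular matrix.
\end{itemize}
By Lemma \ref{L:lift}, $\nu(V\circ a_t)=\mu(V)+o(1)$ uniformly for $|t|\le L$. With the second part of \eqref{E:count} this gives
\begin{equation}\label{E:mean}
\nu(\w_k)\le\mu(V)+o(1)\qquad(-K\le k<K).
\end{equation}

The \emph{type} of $x$ is the vector $p=(p_k)_{-K\le k<K}$ with $p_k=\lceil K\w_k(x)\rceil/K$. The number of types is bounded in terms of $K$. A type has a future profile and a past profile,
\[G_p(u)=\int_0^up_{\lfloor Kv\rfloor}\,dv,\qquad G'_p(u)=\int_0^up_{-1-\lfloor Kv\rfloor}\,dv.\]
For $i=1,2$ define
\begin{align*}
A_i(x,p)&=\{|s|\le\tfrac12:\ \w_k(x\bar n_s)\le p_k+i/K\text{ for }0\le k<K\},\\
A'(x,p)&=\{|s|\le\tfrac12:\ \w_k(xn_s)\le p_k+1/K\text{ for }-K\le k<0\}.
\end{align*}
For large $\lambda$, the sets $A_i(x,p)$ are $(G_p,\eta)$-bounded and $A'(x,p)$ is $(G'_p,\eta)$-bounded. Indeed, the flow for time $kL/K$ maps an unstable arc of length $\delta^{k/K}$ to one of length $1$. So the part of $A_i(x,p)$ in such an arc is covered by $C\delta^{-(p_k+2/K)/K}$ intervals of length $\delta^{(k+1)/K}$. This follows from \eqref{E:count} if $p_k+2/K<1$, and is trivial otherwise. Multiply these bounds over $k$. Rounding $u$ and $v$ to multiples of $1/K$ costs a further factor $\delta^{-2/K}$. The argument for $A'$ is the same.

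Let $\Omega\subset X$ be the set on which, for all $1\le j\le K$,
\begin{equation}\label{E:Omega}
\sum_{k=0}^{j-1}\w_k>\kappa j-2,\qquad\sum_{k=1}^{j}\w_{-k}>\kappa j-2,\qquad\sum_{k=0}^{K-1}\w_k<0.95\,K.
\end{equation}
The profiles of a point of $\Omega$ satisfy \eqref{E:prof}.

\subsubsection{A gain on $\Omega$}
For $z\in X$ of type $p$, put $B(z)=A_1(z,p)\cap[-\frac18,\frac18]$. Define
\[Z=\big\{z\in\Omega:\ \En(B(z))>\delta^{3(1-G_p(1))+3c}\big\},\]
and
\[\sigma(z)=G_p(1)-c\,\one_{\Omega\setminus Z}(z),\qquad\sigma'(z)=G'_p(1)-c\,\one_Z(z).\]
Thus each point of $\Omega$ is credited with a gain, either in its future or in its past.

\begin{lemma}\label{L:gain}
\textup{(i)} For large $\lambda$, each $x\in X$ and each type $p$, the set of $t$ such that $xn_ta_u\bar n_r$ is a point of $Z$ of type $p$, for some $u,r$ with $|t|,|u|,|r|\le\frac18$, is covered by $\delta^{-G'_p(1)+c_0}$ intervals of length $\delta$.

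\textup{(ii)} For each fixed $\tau\in\R$ there are $\delta^{-1}$-Lipschitz functions $F,F':X\to[0,1]$ satisfying \eqref{E:unc}, with $F=1$ on $\{\sigma\le\tau\}$ and $F'=1$ on $\{\sigma'\le1-3\eta-\tau\}$.
\end{lemma}

\begin{proof}
(i) Let $z=xn_ta_u\bar n_r$ have type $p$. Since $a_u\bar n_r$ is lower triangular, $t\in A'(x,p)$. For $s\in B(z)$ put $s''=e^{-u}(r+s)$ and $s'=s''/(1+ts'')$. Then $|s'|\le\frac12$ and $s''=\psi_t(s')$. By \eqref{E:rel}, the point $z\bar n_s=xn_t\bar n_{s''}a_u$ is $x\bar n_{s'}$ times a bounded upper triangular matrix. Hence $s'\in A_2(x,p)$, that is,
\[e^{-u}\big(r+B(z)\big)\subset\psi_t\big(A_2(x,p)\big).\]
If $z\in Z$, the right side has energy at least $e^{-3/8}\delta^{3(1-G_p(1))+3c}$, and this exceeds $\delta^{3(1-G_p(1))+c_0}$. Now apply Proposition \ref{P:energy}.

(ii) Put $\tau'=1-3\eta-\tau$, $S=\{\sigma\le\tau\}$ and $S'=\{\sigma'\le\tau'\}$. Let $F=(1-\operatorname{dist}(\cdot,S)/\delta)_+$, and define $F'$ from $S'$ in the same way.

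Every $z$ satisfies $\En(B(z))^{1/3}\le\delta^{1-\sigma(z)-\eta}$. On $\Omega\setminus Z$ this is the definition of $Z$, and elsewhere it follows from $\En(B)\le|B|^3$. Fix $x$, a type $p$ and an interval of length $\frac18$. Consider those $s$ in the interval for which $x\bar n_s$ is within $\delta$ of a point of $S$ of type $p$. Choose one of them, $s_0$, and a corresponding $z_0\in S$. For any other such $s$, the point $z_0\bar n_{s-s_0}$ is within $O(\delta)$ of a point of type $p$, so $s\in s_0+B(z_0)$. Summing over boundedly many types and intervals gives $e_*\le C\delta^{1-\tau-\eta}$.

Next suppose that $|t|\le\frac1{10}$ and $F'(xn_t)\ne0$. Then some $z=xn_{t'}a_u\bar n_r$ with $|t'-t|+|u|+|r|=O(\delta)$ lies in $S'$. If $z$ has type $p$, then $t'\in A'(x,p)$. If moreover $z\in Z$, then $t'$ lies in the set in (i). In both cases $t'$ lies in a set, depending only on $x$, $p$ and the case, that is covered by $\delta^{-\sigma'(z)-\eta}\le\delta^{-\tau'-\eta}$ intervals of length $\delta$. Hence $m_*\le C\delta^{1-\tau'-\eta}$.

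Therefore $Le_*m_*/\delta\le CL\delta^\eta\to0$, and Proposition \ref{P:unc} applies.
\end{proof}

\subsubsection{The set $\Omega$ has positive mass}
Define $\ell$ by $16\ell+\log\ell=\log\lambda$, and from here to the end of Section \ref{S:ded} take $L=2\ell$.

\begin{lemma}\label{L:mass}
If $\mu(V)\le\frac35$, then $\liminf\nu(\Omega)\ge1/1400$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the law of $(\w_k)_{-K\le k<2K}$ under $\nu$ converges to a law $\PP$. By Lemma \ref{L:lift} and \eqref{E:der}, $\PP$ is stationary under shifts of the index. The conditions \eqref{E:Omega} are open, so it suffices to show that they have $\PP$-probability at least $1/1400$.

For $i\in\mathbb Z$, let $\bar\w_i$ be the average of the $\w_k$ with $iK/2\le k<(i+1)K/2$. It depends on the times in $[i\ell,(i+1)\ell]$. Put
\[\beta=\PP\big(\bar\w_0\ge\tfrac15,\ \bar\w_1\le\tfrac45\big).\]
We first show that $\beta\ge1/140$. By stationarity, $\PP(\bar\w_0\ge\frac15)\le\beta+\PP(\bar\w_0>\frac45)$, so
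\begin{equation}\label{E:middle}
\PP\big(\tfrac15\le\bar\w_0\le\tfrac45\big)\le\beta.
\end{equation}
Let $\chi:[0,1]\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\frac15]$ and to $0$ on $[\frac25,1]$, and put $F_i=\chi(\bar\w_i)$. By \eqref{E:middle}, $\EE F_0^2\ge\EE F_0-\beta$. The inequality $F_1>F_0$ forces $\bar\w_0>\frac15$ and $\bar\w_1<\frac25$. Since $\EE F_1=\EE F_0$, it follows that $\EE|F_1-F_0|\le2\beta$.

Apply Proposition \ref{P:unc} with $\ell$ in place of $L$, so that $W=e^{-15\ell}$ and $T_0=15\ell$. Take $F=F_0$, $F'=F_{-1}$ and $H=F_{-8}$. The condition on $H$ holds by \eqref{E:der}. Counting block by block as above, and summing over types, gives $e_*,m_*\le Ce^{-(3/5-1/K)\ell}$. Thus $\ell e^\ell e_*m_*\to0$, and
\begin{equation}\label{E:spect}
\nu_W(F_{-8}F_0)+\nu_{1/\lambda}(F_{-8}F_{-16})\le\nu_{1/\lambda}(F_{-8})+o(1).
\end{equation}
By Lemma \ref{L:lift}(ii) and \eqref{E:der}, we have $\nu_w(|F_1-F_0|)\to\EE|F_1-F_0|$ uniformly for $e^{-14\ell}\le w\le1/\ell$. Likewise $\nu_w(F_0)\to\EE F_0$ and $\nu_w(F_0^2)\to\EE F_0^2$ for $e^{-15\ell}\le w\le1/\ell$. By Lemma \ref{L:lift}(i), therefore, $|F_{i+1}-F_i|$ has mean at most $2\beta+o(1)$ under $\nu_W$ for $-8\le i\le-1$, and under $\nu_{1/\lambda}$ for $-16\le i\le-9$. Replacing $F_{-8}$ in eight steps by $F_0$, or by $F_{-16}$, we see that each term on the left of \eqref{E:spect} is at least $\EE F_0^2-16\beta-o(1)$. The right side tends to $\EE F_0$. Hence
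\[2(\EE F_0-17\beta)\le\EE F_0,\qquad\text{so}\qquad\EE F_0\le34\beta.\]
With \eqref{E:middle} this gives $\PP(\bar\w_0\le\frac45)\le35\beta$. By \eqref{E:mean}, $\frac35\ge\EE\bar\w_0\ge\frac45(1-35\beta)$, and so $\beta\ge1/140$.

Now suppose that $\bar\w_0\ge\frac15$ and $\bar\w_1\le\frac45$. Call $k\in[0,K/2)$ \emph{bad} if it lies in an interval of at most $K+1$ consecutive indices over which the average of $\w$ is less than $\kappa$. Cover the bad indices by such intervals with overlap at most $2$. These intervals lie in $[-K,3K/2)$, so the sum of $\w_k$ over bad $k$ is at most $5\kappa K=K/20$. The sum over all $k\in[0,K/2)$ is at least $K/10$. Hence at least $K/20$ indices are not bad.

For each of them, the shifted sequence $(\w_{k+i})_i$ satisfies \eqref{E:Omega}. The first two conditions hold because $k$ is not bad. The third holds because $[k,k+K)$ contains $[K/2,K)$ and $\bar\w_1\le\frac45$. By stationarity, the probability of \eqref{E:Omega} is at least $\beta/10$.
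\end{proof}

\begin{proof}[Proof of Theorem \ref{T:entropy}]
We may assume that $\mu(V)\le\frac35$. By Lemma \ref{L:gain}(ii), for every $\tau$,
\[\nu(\sigma\le\tau)\le\nu\big(1-3\eta-\sigma'<\tau\big)+o(1).\]
Integrating over $\tau\in[-2,2]$ gives $\nu(\sigma)+\nu(\sigma')\ge1-3\eta-o(1)$. On the other hand,
\[\sigma+\sigma'=G_p(1)+G'_p(1)-c\,\one_\Omega.\]
So \eqref{E:mean} and Lemma \ref{L:mass} yield
\[2\mu(V)+\frac2K-\frac c{1400}\ge1-3\eta.\]
Letting $K\to\infty$ gives $\mu(V)\ge\frac12+c_*$, and \eqref{E:dual} completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{L:lift}}\label{S:lift}
Part (i) follows from $\pi(a_t)\gamma_w=e^{i\lambda t}\gamma_{we^t}$.

For (ii), consider the Hermitian form $Q(f,f')=\int_XF\,\Phi_f\overline{\Phi_{f'}}\,dx$. The generators of $\pi(n_s)$ and $\pi(\bar n_s)$ are
\[N=-\partial_y,\qquad\bar N=(1-2i\lambda)y+y^2\partial_y.\]
Put $\Lambda=y\partial_y+\frac12$. Then $w\partial_w\gamma_w=-\Lambda\gamma_w$, and a direct computation gives
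\[4i\lambda\Lambda=N\bar N+\bar NN+2\Lambda^2+\tfrac12.\]
Since $\|\Lambda^2\gamma_w\|_2$ does not depend on $w$,
\[w\partial_w\nu_w(F)=-\frac1{2\lambda}\operatorname{Im}Q\big((N\bar N+\bar NN)\gamma_w,\gamma_w\big)+O(\lambda^{-1}).\]
Integration by parts on $X$ gives
\begin{align*}
Q(N\bar N\gamma_w,\gamma_w)&=-Q(\bar N\gamma_w,N\gamma_w)+O\big(\|\Ds F\|_\infty\|\bar N\gamma_w\|_2\big),\\
Q(\bar NN\gamma_w,\gamma_w)&=-Q(N\gamma_w,\bar N\gamma_w)+O\big(\|\Du F\|_\infty\|N\gamma_w\|_2\big).
\end{align*}
The sum of the two main terms is real. Also $\|N\gamma_w\|_2\le C/w$ and $\|\bar N\gamma_w\|_2\le C\lambda w$. Therefore
\[|w\partial_w\nu_w(F)|\le C\Big(w\|\Ds F\|_\infty+\frac{\|\Du F\|_\infty}{\lambda w}+\frac1\lambda\Big).\]
Integrating against $dw/w$ proves (ii).

For (iii), let $\zeta=(1+iy)/(1-iy)$. The vectors $e_k=\pi^{-1/2}(1+y^2)^{-1/2+i\lambda}\zeta^k$, $k\in\mathbb Z$, form an orthonormal basis of eigenvectors for the rotations. Let $F$ be a fixed real smooth function with finitely many Fourier modes along the fibers of $X\to M$. Then $Q(e_k,e_{k+i})=0$ unless $|i|\le C$. Zelditch's description of semiclassical measures \cite{Ze} (see also \cite{L1}) states that
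\[\sum_iQ(e_0,e_i)\longrightarrow\mu(F).\]
Depending on conventions, $\mu$ must here be replaced by its image under $\xi\mapsto-\xi$, which affects none of our statements.

The raising operator maps $e_k$ to $(k+\frac12-i\lambda)e_{k+1}$. Integrating by parts with it, we get
\[(k+\tfrac12-i\lambda)\,Q(e_{k+1},e_{k+i+1})-(k+i+\tfrac12-i\lambda)\,Q(e_k,e_{k+i})=O(1).\]
Hence $Q(e_k,e_{k+i})=Q(e_0,e_i)+O(|k|/\lambda)$. Write $f=\gamma_{\lambda^{-1/2}}=\sum f_ke_k$. The rotations are generated by $N-\bar N$, so $\sum k^2|f_k|^2\le C\lambda$. Thus
\[\nu(F)=Q(f,f)=\sum_iQ(e_0,e_i)\langle\zeta^if,f\rangle+O(\lambda^{-1/2}).\]
Since $f$ is supported in $|y|\le\lambda^{-1/2}$, we have $\langle\zeta^if,f\rangle\to1$. Such functions $F$ are dense among real continuous functions, and (iii) follows. \qed

\subsection{Proof of Proposition \ref{P:unc}}\label{S:unc}
Put $w=1/\lambda$, and consider the unit vector
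\[\Psi(x,s)=\gamma_W(s)\,\Phi_{\gamma_w}(xn_s)\qquad\text{in }L^2(X\times\R).\]
We first show that its Fourier transform in $s$ lives on unstable horocycles. We use the unitary Fourier transform. Since $\pi(n_s)$ is translation by $s$, we have $\widehat\Psi(x,\xi)=\Phi_{f_\xi}(x)$, where
\[\widehat{f_\xi}(\theta)=\widehat{\gamma_w}(\theta)\,\widehat{\gamma_W}(\theta+\xi).\]
By Plancherel's theorem,
\begin{align*}
\int\big\|f_\xi-\widehat{\gamma_w}(-\xi)e^{-i\xi y}\gamma_W\big\|_2^2\,d\xi
&=\iint|\widehat{\gamma_w}(\theta-\xi)-\widehat{\gamma_w}(-\xi)|^2|\widehat{\gamma_W}(\theta)|^2\,d\theta\,d\xi\\
&\le C(w/W)^2=o(1).
\end{align*}
Fix $T\ge1$ and write $r=\xi/(2\lambda)$. For $|r|\le T$, the formula for $\pi$ gives
\[\big\|\pi(\bar n_r)\gamma_W-e^{-i\xi y}\gamma_W\big\|_2=O_T(W+\lambda W^2)=o(1).\]
Since $\Phi$ is an isometry, we conclude that
\begin{equation}\label{E:FT}
\widehat\Psi(x,\xi)=\widehat{\gamma_w}(-\xi)\,\Phi_{\gamma_W}(x\bar n_r)+o(1)\qquad\text{in }L^2\big(X\times\{|r|\le T\}\big).
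\end{equation}
In the variable $r$, the probability measure $|\widehat{\gamma_w}(-\xi)|^2d\xi$ does not depend on $\lambda$. Let $q_T$ be the mass it gives to $[-T,T]$.

For fixed $x$, define two operators on $L^2(\R_s)$. Let $\mathcal M_x$ be the Fourier multiplier $F(x\bar n_r)\one_{|r|\le T}$, and let $\mathcal M'_x$ be multiplication by $F'(xn_sa_{-T_0})\one_{|s|\le W}$. The function $H$ changes by $o(1)$ along unstable arcs of length $T$ and along stable arcs of length $W$. So \eqref{E:FT} and the invariance of Haar measure give
\begin{equation}\label{E:three}
\begin{aligned}
\int H(x)\langle\mathcal M_x\Psi,\Psi\rangle\,dx&=q_T\,\nu_W(HF)+o(1),\\
\int H(x)\langle\mathcal M'_x\Psi,\Psi\rangle\,dx&=\nu_w\big(H\cdot(F'\circ a_{-T_0})\big)+o(1),\\
\int H(x)\|\Psi(x,\cdot)\|_2^2\,dx&=\nu_w(H)+o(1).
\end{aligned}
\end{equation}

We claim that $\mathcal M_x+\mathcal M'_x\le1+o(1)$, uniformly in $x$. The symbol of $\mathcal M_x$ vanishes outside a set $\Sigma$ with $\En(\Sigma)^{1/3}\le C_T\lambda e_*$. Since $xn_sa_{-T_0}=xa_{-T_0}n_{s/W}$, the symbol of $\mathcal M'_x$ vanishes outside a set $Y$ with $|Y|\le Wm_*$.

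Let $\|f\|_2=1$, with $\widehat f$ vanishing outside $\Sigma$, and put $\mathcal K=\En(\Sigma)^{1/3}$. Split $\widehat f=f_1+f_2$, where $f_1$ is the part on which $|\widehat f|^2>1/\mathcal K$. Then $\|f_1\|_1^2\le\mathcal K$, so $\|f_1*f_1\|_2^2\le\mathcal K$. Also $\|f_2*f_2\|_2^2\le\mathcal K^{-2}\En(\Sigma)=\mathcal K$. Hence $\|f\|_4^4\le C\mathcal K$, and
\[\|\one_Yf\|_2^4\le|Y|\,\|f\|_4^4\le C_T\lambda We_*m_*=C_TLe_*m_*/\delta\to0.\]
So the orthogonal projections $\Pi\ge\mathcal M_x$ and $\Pi'\ge\mathcal M'_x$ defined by $\Sigma$ and $Y$ satisfy $\|\Pi'\Pi\|\to0$. The claim follows from $\|\Pi+\Pi'\|\le1+\|\Pi'\Pi\|$.

Insert the claim in \eqref{E:three}, and let first $\lambda$ and then $T$ tend to infinity. This proves \eqref{E:uncH}. To get \eqref{E:unc}, take $H=1$. For $\delta^{-1}$-Lipschitz functions, Lemma \ref{L:lift} gives
\[\nu_W(F)=\nu(F)+o(1),\qquad\nu_{1/\lambda}(F'\circ a_{-T_0})=\nu_{\delta/L}(F')=\nu(F')+o(1).\]
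This completes the proof. \qed

\subsection{Proof of Proposition \ref{P:energy}}\label{S:energy}
Constants in this subsection are absolute. We use Bourgain's projection theorem \cite{Bo}, in the form given by He \cite[Theorem 1]{He}.

\begin{theorem}[Bourgain]\label{T:B}
For each $\alpha\in(0,1)$ there is $\ep_0>0$ such that the following holds for small $\rho$. Let $B\subset[0,1]^2$ be $\rho$-separated with $\#B\ge\rho^{-2\alpha+\ep_0}$, and let $\mathfrak p$ be a probability measure on $[\frac14,4]$. Suppose that, for $r\ge\rho$, each disc of radius $r$ contains at most $\rho^{-\ep_0}r^{\kappa/2}\#B$ points of $B$, and each interval of length $r$ has $\mathfrak p$-mass at most $\rho^{-\ep_0}r^{\kappa/2}$. Then, for all $\theta$ outside a set of $\mathfrak p$-mass at most $\rho^{\ep_0}$, every $B'\subset B$ with $\#B'\ge\rho^{\ep_0}\#B$ satisfies
\[\big|\{b_1+\theta b_2:(b_1,b_2)\in B'\}\big|_\rho\ge\rho^{-\alpha-\ep_0}.\]
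\end{theorem}

The statement for $(\alpha,\ep_0)$ implies the statement for all nearby $\alpha$ with $\ep_0/2$. By compactness we may fix one $\ep_0<1$ for all $\alpha\in[\kappa/10,1-\kappa/10]$. Put
\[\ep=\ep_0/20,\qquad b=\kappa^2/16,\qquad b'=\ep b/2,\qquad c_0=\kappa b'/20.\]

\begin{lemma}\label{L:lin}
Let $\alpha\in[\kappa/10,1-\kappa/10]$. Let $B_1,B_2\subset[0,1]$ be $\rho$-separated, and let $\mathfrak p$ be a probability measure on $[\frac14,4]$. Suppose that for all intervals with $\rho\le|I|\le1$,
\[\#(B_i\cap I)\le\rho^{-\alpha-\ep}|I|^{\kappa/2},\qquad\mathfrak p(I)\le\rho^{-\ep}|I|^{\kappa/2}.\]
Let $E_\theta$ be the number of pairs of points of $B=B_1\times B_2$ whose images under $b_1+\theta b_2$ differ by at most $C\rho$. Then $\int E_\theta\,d\mathfrak p\le\rho^{-3\alpha+\ep}$ for small $\rho$.
\end{lemma}

\begin{proof}
Partition $\R$ into intervals of length $\rho$, and call the preimage in $B$ of one of them a fiber. Then $E_\theta$ is at most a constant times the sum of the squared sizes of the fibers. Each fiber has at most $C\rho^{-\alpha-\ep}$ points, so $E_\theta\le C\rho^{-\alpha-\ep}\#B$. This suffices if $\#B\le\rho^{-2\alpha+3\ep}$.

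Otherwise Theorem \ref{T:B} applies. Since $\#B\le\rho^{-2\alpha-2\ep}$, the exceptional $\theta$ contribute at most $C\rho^{-3\alpha-3\ep+\ep_0}$. For any other $\theta$, let $B'$ be the union of the fibers with at least $\rho^{-\alpha+4\ep}$ points. There are at most $\rho^{-\alpha-6\ep}$ such fibers, so $\#B'<\rho^{\ep_0}\#B$. Hence
\[E_\theta\le C\big(\rho^{-\alpha-\ep}\#B'+\rho^{-\alpha+4\ep}\#B\big)\le C\rho^{-3\alpha+2\ep}.\qedhere\]
\end{proof}

Next we find a range of scales, short enough for $\psi_t$ to be linear on it, in which Lemma \ref{L:lin} applies.

\begin{lemma}\label{L:block}
If $G$ satisfies \eqref{E:prof}, there is $u\in[b,1-b]$ with
\[G(u+r)-G(u)\ge\kappa r/2\quad(0\le r\le b),\qquad G(u+b)-G(u)\le(1-\kappa/10)\,b.\]
\end{lemma}

\begin{proof}
Call $u\in[b,1-b]$ \emph{regular} if it has the first property. Let $u_1$ minimize $G(u)-\kappa u/2$ on $[b,1]$. Then $\kappa u_1/2-c_0\le G(b)\le b$, so $u_1\le\kappa/4$, and $u_1$ is regular.

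Define the \emph{deficit} of an interval to be its length minus the increment of $G$ over it. Suppose that $[u,u+b]$ has deficit less than $\kappa b/10$ for every regular $u$. Given a regular $u$, let $u'$ minimize $G(v)-v/2$ over $v\in[u+b/4,u+b]$. The deficit of $[u+b/4,u']$ is at least half its length, so $u'\le u+b/2$. If $u'\le1-b$, then for $r\le b$ we have $G(u'+r)-G(u')\ge\frac12\min(r,b/2)\ge r/4$, so $u'$ is regular.

Iterating from $u_1$, we cover $[u_1,1-b/2]$ by at most $4/b$ intervals $[u,u+b]$ with $u$ regular. Thus
\[1-G(1)\le\frac\kappa4+\frac b2+\frac4b\cdot\frac{\kappa b}{10}<\kappa,\]
contrary to \eqref{E:prof}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:energy}]
Take $u$ from Lemma \ref{L:block}, and put
\[v=u+b,\qquad\rho=\delta^b,\qquad\alpha=\big(G(v)-G(u)\big)/b\in[\kappa/2,1-\kappa/10].\]
Suppose that the conclusion fails. Let $\mathfrak p$ be the uniform measure on a maximal $\delta$-separated subset of the exceptional set. Since $A'$ is $(G',c_0)$-bounded, \eqref{E:prof} gives
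\begin{equation}\label{E:frost}
\mathfrak p(I)\le C\delta^{-3c_0}|I|^\kappa\qquad(|I|\ge\delta).
\end{equation}

Let $\mathcal A$ be a maximal $\delta^v$-separated subset of $A$. Let $E(t)$ be the number of $(s_1,\dots,s_4)\in\mathcal A^4$ with
\[|\psi_t(s_1)+\psi_t(s_2)-\psi_t(s_3)-\psi_t(s_4)|\le C\delta^v.\]
For $|t|\le\frac12$, the maps $\psi_t$ are uniformly smooth and bi-Lipschitz on $[-\frac12,\frac12]$. An interval of length $\delta^v$ meets $A$ in measure at most $\delta^{1+G(v)-G(1)-c_0}$. Hence
\begin{equation}\label{E:coarse}
\En(\psi_t(A))\le C\delta^{3(1+G(v)-G(1)-c_0)}E(t).
\end{equation}

Partition $[-\frac12,\frac12]$ into intervals of length $\delta^u$, the last possibly shorter. At most $n=C\delta^{-G(u)-c_0}$ of them meet $A$. For two of these, $I_1$ and $I_2$, let $E(t;I_1,I_2)$ count the quadruples above with $s_1,s_3\in I_1$ and $s_2,s_4\in I_2$. A given interval of length $\delta^v$ meets $\psi_t(I_1)+\psi_t(I_2)$ for at most $Cn$ pairs $(I_1,I_2)$. By the Cauchy--Schwarz inequality,
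\begin{equation}\label{E:split}
E(t)\le Cn\sum_{I_1,I_2}E(t;I_1,I_2).
\end{equation}

Let $y_i$ be the left endpoint of $I_i$, and put $B_i=\delta^{-u}\big((\mathcal A\cap I_i)-y_i\big)$. These sets are $\rho$-separated. By Lemma \ref{L:block}, for an interval $I$ of length $\delta^r$ with $0\le r\le b$,
\[\#(B_i\cap I)\le C\delta^{G(u+r)-G(v)-c_0}\le C\delta^{-c_0}\rho^{-\alpha}|I|^{\kappa/2}.\]
Since $2u\ge v$, the map $\psi_t$ is affine on $I_i$ up to an error $O(\delta^v)$. Therefore $E(t;I_1,I_2)\le E_{\theta(t)}$ in the notation of Lemma \ref{L:lin}, where
\[\theta(t)=\frac{\psi_t'(y_2)}{\psi_t'(y_1)}=\Big(\frac{1-ty_1}{1-ty_2}\Big)^2\in[\tfrac14,4],\qquad
\frac{\theta'(t)}{\theta(t)}=\frac{2(y_2-y_1)}{(1-ty_1)(1-ty_2)}.\]
The last identity is where the nonlinearity enters.

If $|y_1-y_2|\ge\delta^{b'}$, then by \eqref{E:frost} the image of $\mathfrak p$ under $\theta$ gives mass at most $C\delta^{-3c_0-\kappa b'}|I|^\kappa\le\rho^{-\ep}|I|^{\kappa/2}$ to each interval with $\rho\le|I|\le1$. So Lemma \ref{L:lin} gives
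\[\int E(t;I_1,I_2)\,d\mathfrak p(t)\le\rho^{-3\alpha+\ep}.\]
For each $I_1$, the number of $I_2$ with $|y_1-y_2|<\delta^{b'}$ is at most $C\delta^{G(b')-G(u)-c_0}\le C\delta^{\kappa b'-G(u)-2c_0}$. For these pairs we use the trivial bound $E(t;I_1,I_2)\le C\delta^{-3c_0}\rho^{-3\alpha}$. Since $\rho^\ep\le\delta^{\kappa b'}$, it follows from \eqref{E:split} that
\[\int E(t)\,d\mathfrak p(t)\le C\delta^{-3G(v)+\kappa b'-7c_0}.\]
With \eqref{E:coarse} and $\kappa b'=20c_0$ we obtain
\[\int\En(\psi_t(A))\,d\mathfrak p(t)\le C\delta^{3(1-G(1))+10c_0}.\]
But the integrand is at least $\delta^{3(1-G(1))+c_0}$ on the support of $\mathfrak p$. This is a contradiction for small $\delta$.
\end{proof}

\section{Proof of Theorem \ref{T:half}}
We use Lemma \ref{L:gain} again, now with $L$ growing slowly. Let
\[\mathcal T=\{z:\ h(\mu_z)\le\tfrac12+\tfrac c4\}.\]
Since $c_*\le c/4$, it suffices to show that $\mu(\mathcal T)\le\frac12$. Fix $\ep>0$ and a large even $K$ with $2\ep+2/K+3\eta<c/4$.

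By \eqref{E:dual}, choose $V$ with $P(-V)<0$ and $\mu(V)\le h(\mu)+\ep^2$. Put $V^*(z)=\mu_z(V)$. The variational principle gives $V^*(z)\ge h(\mu_z)$. Since $h(\mu)=\int h(\mu_z)\,d\mu$, we have $V^*(z)\le h(\mu_z)+\ep$ outside a set of $\mu$-measure $\ep$.

Let $\mathcal B_L(z,\varrho)$ be the set of points whose orbits stay within $\varrho$ of that of $z$ during the times $[-L,0]$. The theorem of Brin and Katok \cite{BK} states that, for $\mu$-almost every $z$,
\[\lim_{\varrho\to0}\liminf_{L\to\infty}-\frac1L\log\mu\big(\mathcal B_L(z,\varrho)\big)=h(\mu_z).\]
So there is $\varrho>0$ such that, outside a set of measure $\ep$ and for all large $L$,
\begin{equation}\label{E:BK}
\mu\big(\mathcal B_L(z,\varrho)\big)\le\delta^{h(\mu_z)-\ep}.
\end{equation}

By Lemma \ref{L:lift}(iii), we can let $L\to\infty$ so slowly that $\nu(F)-\mu(F)\to0$ uniformly over $\delta^{-1}$-Lipschitz functions $F:X\to[0,1]$. Lemma \ref{L:gain}(ii), with $\tau=\frac12-\frac c2$, then gives
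\begin{equation}\label{E:final}
\mu\big(\sigma\le\tfrac12-\tfrac c2\big)+\mu\big(\sigma'\le\tfrac12+\tfrac c2-3\eta\big)\le1+o(1).
\end{equation}

Let $\mathcal T_L$ be the set of $z\in\mathcal T$ that satisfy \eqref{E:BK}, $V^*(z)\le h(\mu_z)+\ep$, and $|\w_k(z)-V^*(z)|\le1/K$ for $-K\le k<K$. By the mean ergodic theorem, $\mu(\mathcal T_L)\ge\mu(\mathcal T)-2\ep-o(1)$. If $z\in\mathcal T_L$ has type $p$, then
\begin{equation}\label{E:types}
\max\{G_p(1),G'_p(1)\}\le V^*(z)+2/K\le h(\mu_z)+\ep+2/K.
\end{equation}

We claim that $\mu(\mathcal T_L\cap Z)\to0$. Cover $X$ by finitely many boxes $\{xn_ta_u\bar n_r:|t|,|u|,|r|\le\frac18\}$. By \eqref{E:rel}, the part of a box on which $t$ lies in a given interval of length $\delta$ splits into boundedly many pieces, each contained in $\mathcal B_L(z,\varrho)$ for every one of its points $z$. By Lemma \ref{L:gain}(i), the points of $Z$ of type $p$ are covered by $C\delta^{-G'_p(1)+c_0}$ such pieces. By \eqref{E:BK} and \eqref{E:types}, a piece that contains a point of $\mathcal T_L$ of type $p$ has measure at most $\delta^{G'_p(1)-2\ep-2/K}$. So $\mu(\mathcal T_L\cap Z)\le C\delta^{c_0-2\ep-2/K}\to0$, as claimed.

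Let $z\in\mathcal T_L\setminus Z$. By \eqref{E:types}, $\sigma'(z)\le\frac12+\frac c2-3\eta$. If $V^*(z)<\frac14$, then $\sigma(z)\le\frac14+\frac2K\le\frac12-\frac c2$. If $V^*(z)\ge\frac14$, then $z$ satisfies \eqref{E:Omega}, so $\sigma(z)=G_p(1)-c\le\frac12-\frac c2$. Thus both sets in \eqref{E:final} contain $\mathcal T_L\setminus Z$, and $2(\mu(\mathcal T)-2\ep)\le1$. Letting $\ep\to0$ completes the proof. \qed

\subsection{Proof of Corollary \ref{C:ac}}
After passing to a further subsequence, the limit is the projection to $M$ of a semiclassical measure $\mu$. An ergodic invariant measure on $S^*M$ with entropy $h$ has Hausdorff dimension $1+2h$ \cite{LY}. Ledrappier and Lindenstrauss \cite{LL} proved that an invariant measure of dimension greater than $2$ projects to an absolutely continuous measure on $M$. So every $\mu_z$ with $h(\mu_z)>\frac12$ has absolutely continuous projection, and hence so does their integral. By Theorem \ref{T:half}, these components have total mass at least $\frac12$. \qed

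\end{document}
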